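\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools,microtype}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{Question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\sa}{\mathrm{sa}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\Her}{\operatorname{Her}}
\newcommand{\rc}{\operatorname{rc}}
\newcommand{\gen}{\operatorname{gen}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\rr}{\operatorname{rr}}
\title[Generators and the radius of comparison]{A sharp generation theorem for unital $C^*$-algebras with finite radius of comparison}
\author{Claude}
\date{Autonomous unpublished manuscript}

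\begin{document}
\begin{abstract}
We determine how much comparison is needed to bound the number of generators of a separable simple unital $C^*$-algebra with a trace. If its radius of comparison with respect to traces is less than an integer $n$, then a generic $(n+1)$-tuple of self-adjoint elements generates it. In particular, the algebra is singly generated if the radius is less than one. The bound on the number of generators also holds for non-simple algebras without finite-dimensional representations. It is optimal for every $n$: there is a simple unital AH algebra with radius of comparison $n$ that needs $n+2$ self-adjoint generators. We also construct a separable simple unital AH algebra that is not finitely generated.
\end{abstract}
\maketitle

\section{Introduction}
The generator problem for von Neumann algebras was recently settled by OpenAI \cite{SG}: every $\mathrm{II}_1$ factor with separable predual has a single generator. Its counterpart for separable simple unital $C^*$-algebras, posed in \cite[Question 1.2]{TW} and \cite[Problem XCVI]{STW}, has a negative answer by an AH example of Elliott, Li and Niu \cite{ELN1}.

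The known general positive results rest on regularity. Thiel and Winter \cite{TW} treated $\mathcal Z$-stable algebras. Bouwen, Castillejos and Curda \cite{BCC} treated several classes with comparison, and Ma \cite{Ma} treated simple algebras with strict comparison and complemented partitions of unity (CPoU). Elliott, Li and Niu obtained single generation for all separable simple unital algebras with strict comparison by traces, as a consequence of Theorem \ref{thm:ELN} below.

We first fix the meaning of comparison. Let $A$ be unital with $T(A)\ne\varnothing$ and let $r\geq0$. We say that $A$ has \emph{$r$-comparison} if, for positive elements $a,b$ in matrix algebras over $A$,
\begin{equation}\label{eq:comparison}
 d_\tau(a)+r<d_\tau(b)\quad(\tau\in T(A))\quad\Longrightarrow\quad a\precsim b.
\end{equation}
Strict comparison is the case $r=0$. The \emph{radius of comparison} $\rc(A)\in[0,\infty]$, introduced by Toms \cite{T1}, is the infimum of these $r$. As in \cite{ELN} and \cite{Ma}, we compare by traces. For exact algebras this is the same as comparing by quasitraces \cite{H}.

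\begin{theorem}[{\cite[Theorem 1.2]{ELN}}]\label{thm:ELN}
Let $C$ be a separable unital $C^*$-algebra with $T(C)\neq\varnothing$ that contains the Jiang--Su algebra $\mathcal Z$ unitally. Suppose $a\precsim b$ whenever $a,b\in(C\otimes\mathcal K)_+$ satisfy $d_\tau(a)<d_\tau(b)$ for all $\tau\in T(C)$. Then $C$ is singly generated.
\end{theorem}

Some algebras without strict comparison are singly generated too, such as Villadsen algebras of the first type \cite{LNR} and crossed products by free minimal $\Z^d$-actions \cite{ELN2}. These proofs use the concrete structure of the algebras. This leaves the following question between Theorem \ref{thm:ELN} and the counterexample.

\begin{Question}\label{q:main}
How far can comparison fail before single generation is lost? Beyond that point, does the radius of comparison bound the number of generators?
\end{Question}

We answer both parts exactly. Write $\gen(A)$ for the least number of self-adjoint elements that generate $A$, so that $A$ is singly generated if and only if $\gen(A)\leq2$.

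\begin{theorem}\label{thm:main}
Let $A$ be separable and unital with $T(A)\ne\varnothing$ and with no nonzero finite-dimensional representations. Let $n\geq1$ be an integer with $\rc(A)<n$. Then
\[
 \gen(A)\leq n+1.
\]
If $A$ is simple, then the generating tuples form a dense $G_\delta$ subset of $A_\sa^{n+1}$.
\end{theorem}

There is no assumption of nuclearity, divisibility or stable rank one, and none on the trace simplex. The constant cannot be improved for any $n$, and the inequality must be strict.

\begin{theorem}\label{thm:sharp}
For every $n\in\{1,2,\dots,\infty\}$ there is a separable simple unital AH algebra $A$ with a unique trace such that
\[
 \rc(A)=n,\qquad \gen(A)=n+2.
\]
In particular, a separable simple unital nuclear $C^*$-algebra need not be finitely generated.
\end{theorem}

The case $n=1$ locates the threshold in the generator problem.

\begin{corollary}\label{cor:single}
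Every separable simple unital $C^*$-algebra with $T(A)\neq\varnothing$ and $\rc(A)<1$ is singly generated. There is a separable simple unital AH algebra with $\rc(A)=1$ that is not.
\end{corollary}

Thiel's generator rank $\gr(A)$ of a separable algebra is the least $n$ such that generating tuples are dense in $A_\sa^{n+1}$. It dominates the real rank, and it is at most one for matrix algebras \cite{Th1}. Thus comparison bounds both ranks.

\begin{corollary}\label{cor:rank}
Let $A$ be separable, simple and unital with $T(A)\neq\varnothing$ and $\rc(A)<\infty$. Then
\[
 \rr(A)\leq\gr(A)\leq\lfloor\rc(A)\rfloor+1.
\]
The second inequality is an equality for the algebras of Theorem \ref{thm:sharp} with $n$ finite.
\end{corollary}

The constant is the one suggested by homogeneous algebras. For $k\geq2$, the algebra $C(Y,M_k)$ has generator rank $\lceil(\dim Y+1)/(2k-2)\rceil$ by \cite{Th2}, and its radius of comparison is about $\dim Y/2k$ when $Y$ is a manifold. Theorem \ref{thm:main} says that this general position estimate survives when there is no underlying space. It may be compared with the theorem of Gutman and Tsukamoto \cite{GT} that a minimal system of mean dimension less than $N/2$ embeds into the shift on $([0,1]^N)^\Z$.

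\subsection*{Outline of the paper:}
In Section \ref{sec:traces} we show that the uniform tracial completion is regular enough for Theorem \ref{thm:ELN} to apply inside it. That theorem, whose proof adapts the method of \cite{SG}, is the only result from the recent preprints on which we rely. In Section \ref{sec:small} we show that a hereditary subalgebra of tracial size $1/m$ needs only $O(m)$ generators. Since an $m\times m$ matrix has room for about $m^2/2$ of them, this gives small hereditary subalgebras that are singly generated. In Section \ref{sec:final} we plant one of these in a given tuple. One coordinate of the tuple spreads it over all of $A$ except a tracially small part, and the other $n$ coordinates reach that part. Only this last step needs $\rc(A)<n$. The examples are constructed in Section \ref{sec:sharp}.

\section{Local and uniform rank estimates in traces}\label{sec:traces}
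Throughout Sections \ref{sec:traces}--\ref{sec:final}, the algebra $A$ is separable and unital, $X=T(A)\neq\varnothing$, $A$ has no nonzero finite-dimensional representations, and $A$ has $r$-comparison for a fixed $r<\infty$. In particular, $\pi_\tau(A)''$ is a $\mathrm{II}_1$ factor for $\tau\in\partial_eX$. We write $\Her(a)=\overline{aAa}$ for $a\in A_+$.

Let $\M$ be the uniform tracial completion of $A$ with respect to $\norm{x}_{2,X}=\sup_{\tau\in X}\tau(x^*x)^{1/2}$; see \cite{TC}. It is the $C^*$-algebra of bounded $\norm{\cdot}_{2,X}$-Cauchy sequences modulo null sequences, and its unit ball is $\norm{\cdot}_{2,X}$-complete. Each $\pi_\tau$ extends to a map $\M\to\pi_\tau(A)''$, and $\tau\mapsto\tau(x)$ is continuous on $X$ for $x\in\M$. The canonical map $A\to\M$ may have a kernel; we omit this map from the notation.

For a rectangular matrix $y$ over $A$, $\M$ or $\pi_\tau(A)''$, let $d_\tau(y)$ be the unnormalized trace of the support projection of $y^*y$ over $\pi_\tau(A)''$. We call it the rank of $y$. One has
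\[
 d_\tau(y^*)=d_\tau(y),\qquad d_\tau(y+z)\leq d_\tau(y)+d_\tau(z),\qquad d_\tau(yz)\leq\min\{d_\tau(y),d_\tau(z)\}.
\]
For self-adjoint $a$, let $\mu_{a,\tau}$ be its spectral distribution. The function $(a,\tau)\mapsto\mu_{a,\tau}(S)$ is upper semicontinuous for closed $S$ and lower semicontinuous for open $S$. By Chebyshev's inequality, for each $\varepsilon>0$ there is a self-adjoint $c\in C^*(a)$ with
\begin{equation}\label{eq:cheb}
 \norm{a-c}\leq\varepsilon,\qquad d_\tau(c)\leq\varepsilon^{-2}\norm{a}_{2,X}^2\quad(\tau\in X).
\end{equation}

For a $C^*$-subalgebra $C\subset A$, let $C^-\subset\M$ be the image of the $C^*$-algebra of bounded Cauchy sequences in $C$. Elements of $C^-$ lift to such sequences with the same norm bound, preserving self-adjointness or positivity. Completely positive contractive (c.p.c.) order zero maps $M_m\to C^-$ also lift, because the cone over $M_m$ is projective; see \cite{L} and \cite{WZ}. The same holds with $\norm{\cdot}_{2,\tau}$ for the weak closure of $\pi_\tau(C)$. If $a\in A_+$ and $\tau\mapsto d_\tau(a)$ is continuous, then by Dini's theorem $a^{1/j}$ converges in $\norm{\cdot}_{2,X}$ to a projection $p\in\M$, the \emph{support} of $a$, and $\Her(a)^-=p\M p$. Supports exist in the same way for $a\in\M_+$.

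We begin with a standard consequence of comparison.

\begin{lemma}\label{lem:sr}
If $s>r+2$, then the left invertible columns are dense in $A^s$.
\end{lemma}
\begin{proof}
Let $y\in A^s$ and $\varepsilon>0$. Put $b=(\varepsilon-|y^*|)_+\in M_s(A)$ and $y_1=g(|y^*|)y$, where $g(t)=(t-\varepsilon)_+/t$. Then $\norm{y-y_1}\leq\varepsilon$, $by_1=0$, and $d_\tau(b)\geq s-1>1+r$. Hence $1_A\precsim b$, so $z^*bz$ is invertible for some $z\in A^s$. The column $v=b^{1/2}z(z^*bz)^{-1/2}$ satisfies $v^*v=1$ and $v^*y_1=0$. Thus $y_1+\varepsilon v$ is left invertible.
\end{proof}

The next lemma removes an atom from all spectral distributions at once. The idea is that a kernel of positive trace contains about $m^2$ independent blocks of size about $1/m$, while $O(m)$ such blocks suffice to fill a thin column of $A^s$. A Baire argument lets us work near one extreme trace.

\begin{lemma}\label{lem:atoms}
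Let $D\subset A$ be a hereditary subalgebra. The elements $a\in D_\sa$ with $\mu_{a,\tau}(\{1\})=0$ for all $\tau\in X$ are dense in $D_\sa$.
\end{lemma}
\begin{proof}
Write $\kappa_a(\tau)=\mu_{a,\tau}(\{1\})$. Fix a countable family $\mathcal F$ of nonempty compact subsets of $X$ that contains a neighborhood base at every point. For $F\in\mathcal F$, the function $a\mapsto\max_F\kappa_a$ is upper semicontinuous on $D_\sa$, so its points of continuity form a residual set. It suffices to show that $\kappa_a=0$ whenever all these functions are continuous at $a$.

Suppose not. Since $\kappa_a$ is affine and upper semicontinuous, there is $\tau\in\partial_eX$ with $\kappa=\kappa_a(\tau)>0$. Fix an integer $s>r+2$, choose integers $m,\ell$ with
\[
 \ell\geq2m/\kappa,\qquad m(m-1)/2\geq s\ell,
\]
and put $\theta=1/(2s\ell^2)$. Choose an open interval $I\subset(1/2,3/2)$ containing $1$ with $\mu_{a,\tau}(\overline I)<\kappa+\theta/2$. Let $C=\Her(\chi(a))\subset D$, where $\chi\geq0$ is continuous and $\{\chi>0\}=I$.

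The weak closure of $\pi_\tau(C)$ is a corner of trace at least $\kappa$ in a $\mathrm{II}_1$ factor. So there is a c.p.c.\ order zero map $\varphi:M_m\to C$ with $\tau(\varphi(e_{11}))>\kappa/2m$. Put $v_j=\varphi(e_{j1})$ and $h=\varphi(e_{11})^2$. Then $v_i^*v_j=\delta_{ij}h$ and $d_\tau(h)>1/\ell$. By comparison in the factor and Kaplansky's density theorem, there are $t_1,\dots,t_\ell\in A$ such that $T=\sum_lt_lht_l^*$ has $d_\tau(T)>1-1/(2s\ell)$. By semicontinuity, there are $\eta>0$ and $F\in\mathcal F$ containing $\tau$ such that
\begin{equation}\label{eq:nbhd}
 \mu_{a,\sigma}(\overline I)<\kappa+\frac\theta2,\qquad
 \mu_{T,\sigma}([0,\eta])<\frac1{2s\ell},\qquad
 \mu_{h,\sigma}((\eta,\infty))>\frac1\ell\qquad(\sigma\in F).
\end{equation}

Assign distinct pairs $i(\alpha,l)<j(\alpha,l)$ in $\{1,\dots,m\}$ to the indices $1\leq\alpha\leq s$, $1\leq l\leq\ell$. Define a linear map $Y:A\to A^s$ by
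\[
 Y(x)_\alpha=\sum_{l=1}^\ell t_l\,v_{i(\alpha,l)}^*\,x\,v_{j(\alpha,l)}.
\]
By Lemma \ref{lem:sr}, there are arbitrarily small $k\in A^s$ such that $Y(a-1)+k$ is left invertible. With $g(t)=1/\max\{t,\eta\}$, set
\[
 Z=\sum_{\alpha,l}v_{i(\alpha,l)}\,t_l^*\,g(T)\,k_\alpha\,g(h)\,v_{j(\alpha,l)}^*\in C,\qquad a'=a+Z+Z^*\in D_\sa.
\]
Then $a'\to a$ as $k\to0$. Moreover $Y(Z^*)=0$ and $Y(Z)_\alpha=Tg(T)k_\alpha g(h)h$. For $c=(h-\eta)_+$ one has $g(h)hc=c$, and therefore
\[
 Y(a'-1)c=(Y(a-1)+k)c-\bigl((1-Tg(T))k_\alpha c\bigr)_{\alpha=1}^s.
\]
Let $\sigma\in F$. By \eqref{eq:nbhd}, the first term on the right has rank $d_\sigma(c)>1/\ell$ and the second has rank less than $1/(2\ell)$. Hence $d_\sigma(Y(a'-1))>1/(2\ell)$.

Let $P=1_I(a)\in\pi_\sigma(A)''$, which acts as a unit on $C$. The column $Y(a'-1)$ is a sum of $s\ell$ terms, each having $P(a'-1)P$ as a factor. Thus $d_\sigma(P(a'-1)P)>\theta$. Also $a'$ commutes with $P$ and agrees with $a$ on $1-P$. It follows that
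\[
 \kappa_{a'}(\sigma)=\sigma(P)-d_\sigma(P(a'-1)P)<\kappa-\theta/2\qquad(\sigma\in F).
\]
Since $\max_F\kappa_a\geq\kappa$, this contradicts continuity at $a$.
\end{proof}

Real rank zero of $\M$ is proved under CPoU in \cite{ET}, and under strict comparison and divisibility in \cite{EHS}. Related results for tracial sequence algebras appear in \cite{F} and \cite{KT}. We need it under our standing assumptions.

\begin{lemma}\label{lem:rr0}
The algebra $\M$ has real rank zero.
\end{lemma}
\begin{proof}
The set $O_j=\{a\in\M_\sa:\max_\tau\mu_{a,\tau}(\{1\})<1/j\}$ is norm open. To see that it is dense, let $a\in\M_\sa$ and $\varepsilon>0$. By \eqref{eq:cheb}, there are $a_0\in A_\sa$ and $c\in\M_\sa$ with $\norm{a-a_0-c}\leq\varepsilon$ and $\sup_\tau d_\tau(c)<1/j$. Lemma \ref{lem:atoms} gives $a_1\in A_\sa$ within $\varepsilon$ of $a_0$ with $d_\tau(a_1-1)=1$ for all $\tau$. Then $a_1+c\in O_j$.

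By Baire's theorem, $\bigcap_jO_j$ is dense. For $a$ in this set, the lower semicontinuous functions $d_\tau((a-1)_+)$ and $d_\tau((1-a)_+)$ add up to $1$, so they are continuous. Let $p\in\M$ be the support of $(a-1)_+$. Then $(2p-1)(a-1)=|a-1|$, and the self-adjoint element $a-1+\varepsilon(2p-1)$ is invertible for every $\varepsilon>0$.
\end{proof}

We freely use that real rank zero passes to matrix algebras and hereditary subalgebras, and that it gives approximate units of projections \cite{BP}. For projections $p,q$, we call an element $y=qyp$ \emph{injective} if $y^*y$ is invertible in the corner of $p$. Its range projection $y(y^*y)^{-1}y^*\leq q$ is then equivalent to $p$.

\begin{lemma}\label{lem:proj}
Let $p,q\in M_k(\M)$ be projections with $\tau(p)\leq\tau(q)$ for all $\tau\in X$. Then $p\precsim q$, and the injective elements are norm dense in $qM_k(\M)p$.
\end{lemma}
\begin{proof}
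Let $y=qyp$ and $\varepsilon>0$. Take a projection $e\leq p$ far enough along an approximate unit of the hereditary subalgebra generated by $(y^*y-\varepsilon^2/4)_+$. Then $\norm{y(p-e)}<\varepsilon$, and $ye$ is injective on $e$. In particular $ye=v|ye|$ for a partial isometry $v$ with $v^*v=e$ and $vv^*\leq q$.

Let $(y_j)$ be a dense sequence in $M_k(A)$ in which every term occurs infinitely often. Put $p_0=p$ and $q_0=q$. Applying the above to $q_{j-1}y_jp_{j-1}$, we obtain partial isometries $v_j$ and projections
\[
 p_j=p_{j-1}-v_j^*v_j,\qquad q_j=q_{j-1}-v_jv_j^*,\qquad\text{with}\quad\norm{q_jy_jp_j}<1/j.
\]
For $\tau\in\partial_eX$, the limits $p_\infty,q_\infty$ in the factor $M_k(\pi_\tau(A)'')$ satisfy $q_\infty yp_\infty=0$ for all $y$. One of them is therefore zero, and $\tau(p_\infty)\leq\tau(q_\infty)$ gives $p_\infty=0$. So the upper semicontinuous affine function $\inf_j\tau(p_j)$ vanishes on $\partial_eX$, and hence on $X$. By Dini's theorem, $\sum_jv_j$ converges in $\norm{\cdot}_{2,X}$, and its limit implements $p\precsim q$.

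For density, take $y,e,v$ as in the first paragraph. We now know that there is $w$ with $w^*w=p-e$ and $ww^*\leq q-vv^*$. Then $ye+\varepsilon w$ is injective and within $2\varepsilon$ of $y$.
\end{proof}

We can now apply Theorem \ref{thm:ELN} in the corners of $\M$.

\begin{proposition}\label{prop:corner}
Let $p\in\M$ be a projection with $\tau(p)>0$ for all $\tau\in X$.
\begin{enumerate}
\item For $m\geq1$ and $\delta>0$ there is a $*$-homomorphism $\rho:M_m\to p\M p$ with $\tau(\rho(1))>(1-\delta)\tau(p)$ for all $\tau\in X$.
\item Every norm-separable subset of $p\M p$ lies in a singly generated $C^*$-subalgebra of $p\M p$.
\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma \ref{lem:proj}, $p$ is full in $\M$. Since $\M$ contains a unital image of $A$, neither $\M$ nor its full corner $p\M p$ has a nonzero finite-dimensional representation. By a theorem of Elliott and R\o rdam \cite{ER}, every unital $C^*$-algebra of real rank zero with this property contains $\mathcal Z$ unitally. Fix such a copy in $p\M p$.

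(1) Take a c.p.c.\ order zero map $\varphi:M_m\to\mathcal Z$ with $\tau_{\mathcal Z}(\varphi(1))>1-\delta$. A projection $e$ far enough along an approximate unit of $\overline{\varphi(e_{11})\M\varphi(e_{11})}$ satisfies $(1-\delta)\tau(p)<m\tau(e)\leq\tau(p)$ for all $\tau$. By Lemma \ref{lem:proj}, $p$ dominates $m$ orthogonal copies of $e$.

(2) By the usual countable closure argument, there is a separable $C^*$-subalgebra $C\subset p\M p$ of real rank zero that contains $\mathcal Z$ and the given set, and such that projections over $C$ which are subequivalent over $\M$ are subequivalent over $C$. Each $\tau(\cdot)/\tau(p)$, $\tau\in X$, is a tracial state on $C$. Suppose $a,b\in(C\otimes\mathcal K)_+$ and $d_\tau(a)<d_\tau(b)$ for all $\tau\in X$. Let $(e_i)$ and $(f_j)$ be increasing approximate units of projections for the hereditary subalgebras generated by $a$ and $b$. For each $i$, compactness of $X$ gives $j$ with $\tau(e_i)<\tau(f_j)$ on $X$. So $e_i\precsim f_j\precsim b$ in $C\otimes\mathcal K$, and hence $a\precsim b$. Theorem \ref{thm:ELN} now applies to $C$.
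\end{proof}

\section{Generators for small hereditary subalgebras}\label{sec:small}
Strict comparison is used in \cite{BCC} and \cite{ELN} to store tracially small errors in small corners. With $r$-comparison this is not available, since \eqref{eq:comparison} says nothing about targets of rank below $r$. We store each error in a long column instead. The ranges of different columns are made orthogonal entry by entry, so that one element labels them all. This keeps the cost linear in the length of the column.

\begin{lemma}\label{lem:storage}
Let $D=\Her(b)$, and let $N$ be an integer with $Nd_\tau(b)\geq r+2$ for all $\tau\in X$. Let $c_k\in D_\sa$ and $\delta_k>0$ for $k\geq1$, and suppose
\[
 \sum_k\sup_{\tau\in X}d_\tau(c_k)<\frac1{2N^2}.
\]
Then some $C^*$-subalgebra of $D$ generated by $N+1$ elements contains self-adjoint elements $c_k'$ with $\norm{c_k'-c_k}<\delta_k$ for all $k$.
\end{lemma}
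\begin{proof}
Passing to positive and negative parts, we may assume that $c_k\geq0$ and that the numbers $\alpha_k=\sup_\tau d_\tau(c_k)$ have sum less than $1/N^2$. Put $b_0=b$. We construct orthogonal positive elements $b_k,f_k\in\Her(b_{k-1})$ and elements $V_{k,1},\dots,V_{k,N}\in\overline{f_kD}$ such that
\[
 d_\tau(b_k)\geq d_\tau(b_{k-1})-N\alpha_k,\qquad
 \Bigl\lVert c_k-\sum_iV_{k,i}^*V_{k,i}\Bigr\rVert<\delta_k.
\]
Given $b_{k-1}$, one has $Nd_\tau(b_{k-1})>r+1>r+d_\tau(c_k)$, so $c_k^{1/2}\precsim b_{k-1}\otimes1_N$. Choose $z_i\in A$ with $\sum_iz_i^*b_{k-1}z_i$ so close to $c_k^{1/2}$ that the elements $W_i=b_{k-1}^{1/2}z_ic_k^{1/4}\in D$ satisfy $\norm{c_k-\sum_iW_i^*W_i}<\delta_k$. The element $f=\sum_iW_iW_i^*\in\Her(b_{k-1})$ has rank at most $N\alpha_k$. For $\eta>0$ put
\[
 f_k=(f-\eta)_+,\qquad V_{k,i}=\min\{f_k/\eta,1\}W_i,\qquad b_k=(1-f/\eta)_+\,b_{k-1}\,(1-f/\eta)_+.
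\]
As $\eta\to0$ one has $V_{k,i}\to W_i$. Since $1-(1-f/\eta)_+\in C^*(f)$, all the requirements hold for small $\eta$.

The $f_k$ are pairwise orthogonal. For $\varepsilon_k>0$ decreasing fast enough, define
\[
 G=\sum_k\varepsilon_k\zeta_kf_k,\qquad V_i=\sum_k\varepsilon_kV_{k,i}\quad(1\leq i\leq N),
\]
where the $\zeta_k$ are distinct complex numbers of modulus one. The element $G$ is normal, and its spectrum lies in a union of segments on distinct rays from $0$ whose lengths tend to zero. The function equal to $|z|$ on the $k$th segment and to zero on the others is continuous there. So $f_k\in C^*(G)$. Finally $f_k^{1/j}V_i\to\varepsilon_kV_{k,i}$ as $j\to\infty$. Thus $C^*(G,V_1,\dots,V_N)$ contains $c_k'=\sum_iV_{k,i}^*V_{k,i}$.
\end{proof}

We use this lemma twice: first to bring the tracial generators into $A$, and then to pass from tracial density to norm density.

\begin{proposition}\label{prop:linear}
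Let $b\in A_+$, suppose $\tau\mapsto d_\tau(b)$ is continuous, and let $N$ be an integer with $Nd_\tau(b)\geq r+2$ for all $\tau\in X$. Then $D=\Her(b)$ is generated by $2N+3$ elements.
\end{proposition}
\begin{proof}
Let $p\in\M$ be the support of $b$. By Proposition \ref{prop:corner}(2), there are self-adjoint $y_1,y_2\in p\M p=D^-$ such that $C^*(y_1,y_2)$ contains the image of $D$. Choose bounded sequences $(a_{i,k})_k$ in $D_\sa$ that converge to $y_i$ in $\norm{\cdot}_{2,X}$. If they converge fast enough, then \eqref{eq:cheb} and Lemma \ref{lem:storage} give a subalgebra $B_1\subset D$ with $N+1$ generators and self-adjoint $c'_{i,k}\in B_1$ such that
\[
 \norm{a_{i,k+1}-a_{i,k}-c'_{i,k}}<2^{-k}\qquad(i=1,2,\ k\geq1).
\]
Put $s_i=a_{i,1}+\sum_k(a_{i,k+1}-a_{i,k}-c'_{i,k})\in D_\sa$. The algebra $B_2=C^*(B_1,s_1,s_2)$ is generated by $N+2$ elements. Since $\norm{s_i+\sum_{k<K}c'_{i,k}-a_{i,K}}\to0$, one has $y_i\in B_2^-$. Hence $B_2$ is $\norm{\cdot}_{2,X}$-dense in $D$.

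Let $(z_k)$ be a dense sequence in $D_\sa$ in which every term occurs infinitely often. Choose self-adjoint $w_k\in B_2$ with $\norm{z_k-w_k}_{2,X}$ decreasing fast enough. Then \eqref{eq:cheb} and Lemma \ref{lem:storage} give a subalgebra $B_3\subset D$ with $N+1$ generators such that $z_k-w_k$ is within $1/k$ of $B_3$ in norm. Therefore $D=C^*(B_2,B_3)$.
\end{proof}

The next lemma is a version of the matrix trick of Olsen and Zame \cite{OZ} that does not need a unit.

\begin{lemma}\label{lem:matrix}
Let $m$ be even and let $D$ be a $C^*$-algebra generated by $(m-1)(m-2)/2$ elements. Then $M_m(D)=C^*(y_0,y_1)$ for some strictly positive $y_0$ and self-adjoint $y_1$.
\end{lemma}
\begin{proof}
Let $b\in D$ be strictly positive. Let $T$ be the strictly upper triangular matrix over the unitization of $D$ with $T_{j,j+1}=1$ and with small nonzero multiples of the generators in the positions $(i,j)$, $j\geq i+2$. For even $m$, the imaginary part of the nilpotent shift in $M_m$ is invertible. So we may assume that $\operatorname{Im}T$ is invertible. Put $G=b^{1/2}Tb^{1/2}$ and $B=C^*(G)$.

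Since $G^{m-1}=b^{m-1}e_{1m}$, both $be_{11}$ and $be_{mm}$ lie in $B$. Hence so does the first row $e_{11}G=\lim_jb^{1/j}e_{11}G$. The matrix $G-e_{11}G$ has the same form as $G$, in size $m-1$. By induction $be_{jj}\in B$ for all $j$, and so $e_{ii}Ge_{jj}\in B$ for all $i,j$. The entries $be_{j,j+1}$ generate $M_m(C^*(b))$. Every $w\in D$ lies in the closure of $C^*(b)b^{1/2}wb^{1/2}C^*(b)$, so the other entries give the generators of $D$. Thus $B=M_m(D)$.

Put $y_1=\operatorname{Im}G=b^{1/2}(\operatorname{Im}T)b^{1/2}$. Then $y_1B$ is dense in $B$, so $|y_1|$ is strictly positive. By Cohen's factorization theorem, $|\operatorname{Re}G|^{1/2}=cw$ with $c\in C^*(y_1)$ and $w\in B$. The element
\[
 y_0=\operatorname{Re}G+\norm{w}^2cc^*+|y_1|\geq|y_1|
\]
is strictly positive, and $C^*(y_0,y_1)=B$.
\end{proof}

Comparing the linear bound in Proposition \ref{prop:linear} with the quadratic bound in Lemma \ref{lem:matrix}, we obtain singly generated hereditary subalgebras however large $r$ is.

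\begin{proposition}\label{prop:seed}
Let $D\subset A$ be a hereditary subalgebra on which no $\tau\in X$ vanishes, and let $\delta>0$. There are $y_0\in D_+$, $y_1\in D_\sa$ and $y^\perp\in A_+$ such that $\Her(y_0)=C^*(y_0,y_1)$, $y_0y^\perp=0$, and
\[
 0<d_\tau(y_0)<\delta,\qquad d_\tau(y_0)+d_\tau(y^\perp)=1\qquad(\tau\in X).
\]
\end{proposition}
\begin{proof}
A strictly positive element $b$ of $D$ has $\min_\tau\tau(b)>0$. By Lemma \ref{lem:rr0}, there is a projection $q\in\overline{b\M b}\subset D^-$ with $c=\min_\tau\tau(q)>0$. Fix an integer $L>1/\delta$. For an even $m$ put
\[
 K=Lm,\qquad\gamma=\frac c{2K},\qquad N=\Bigl\lceil\frac{r+2}\gamma\Bigr\rceil.
\]
Since $N$ grows linearly in $m$, we may fix $m$ with $2N+3\leq(m-1)(m-2)/2$.

Apply Proposition \ref{prop:corner}(1) to $q$ and lift. This gives a c.p.c.\ order zero map $\varphi:M_K\to D$ such that $h=\varphi(e_{11})$ satisfies $\tau(h)>\gamma$ on $X$. The map $\varphi$ identifies $\Her(\varphi(1))$ with $M_K(\Her(h))$. Let $f(t)=\min\{(t-1)_+,1\}$. Since $f(th)\geq h-2/t$, one has $\min_\tau\tau(f(th))>\gamma$ for large $t$. Perturbing $th$ by Lemma \ref{lem:atoms}, we find a self-adjoint $g\in\Her(h)$ with
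\[
 \mu_{g,\tau}(\{1\})=0,\qquad d_\tau((g-1)_+)\geq\tau(f(g))>\gamma\qquad(\tau\in X).
\]
The first condition makes $d_\tau((g-1)_+)$ continuous in $\tau$. By Proposition \ref{prop:linear}, $D_0=\Her((g-1)_+)$ is generated by $2N+3$ elements.

Let $G\in M_K(\Her(h))\subset D$ be diagonal with $m$ entries equal to $g$ and the others zero. Then $\Her((G-1)_+)\cong M_m(D_0)$, and Lemma \ref{lem:matrix} provides $y_0,y_1$ in this algebra. One has $0<d_\tau(y_0)\leq m/K<\delta$. Since $\mu_{G,\tau}(\{1\})=m\mu_{g,\tau}(\{1\})=0$, we may take $y^\perp=(1-G)_+$.
\end{proof}

\section{Cyclicity and the final norm generators}\label{sec:final}
If a subalgebra $B\subset A$ contains a hereditary subalgebra $E$ of $A$, then to prove $B=A$ it is enough to show that $BEA$ spans $A$. A frame identity of this kind is also used in \cite{ELN2}. We arrange this cyclicity first in traces, by the classical reduction of a self-adjoint operator to block tridiagonal form, and then in norm.

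\begin{proposition}\label{prop:final}
Let $n>r$ be an integer and let $(x_0,\dots,x_n)\in A_\sa^{n+1}$. Suppose there is a hereditary subalgebra $D$, on which no $\tau\in X$ vanishes, such that
\begin{equation}\label{eq:flat}
 x_0\leq0,\qquad x_0D=0,\qquad Dx_1D=0.
\end{equation}
Then for every $\varepsilon\in(0,1)$ there are self-adjoint $x_i'$ with $\norm{x_i'-x_i}\leq5\varepsilon$ and $C^*(1,x_0',\dots,x_n')=A$.
\end{proposition}
\begin{proof}
Choose $\delta>0$ with
\begin{equation}\label{eq:delta}
 r+16\delta<n\bigl(1-(16n+17)\delta\bigr).
\end{equation}
Take $y_0,y_1,y^\perp$ from Proposition \ref{prop:seed}, scaled so that $\norm{y_0},\norm{y_1}\leq\varepsilon$, and put $E=\Her(y_0)$. The ranks of $y_0$ and $y^\perp$ are lower semicontinuous with sum $1$, hence continuous. Their supports in $\M$ are $p$ and $1-p$, where
\[
 0<\tau(p)<\delta,\qquad x_0p=0,\qquad px_1p=0.
\]

\smallskip\noindent\emph{Step 1: cyclicity in $\M$.}
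Fix an integer $K>1/\min_\tau\tau(p)$. By Proposition \ref{prop:corner}(1), there is a projection $p_0\in\M$ with $(1-\delta)/K<\tau(p_0)\leq1/K$ on $X$. By Lemma \ref{lem:proj}, we may assume $p_0\leq p$. Since $K>1/\delta$, the integer $L=\lfloor(1-\delta)K\rfloor$ satisfies
\begin{equation}\label{eq:L}
 1-3\delta<L\tau(p_0)\leq1-\delta<\tau(1-p)\qquad(\tau\in X).
\end{equation}
We choose orthogonal projections $p_1,\dots,p_L\leq1-p$, all equivalent to $p_0$, and elements $h_0,\dots,h_{L-1}$ of norm less than $\varepsilon/2L$. First choose $h_0\in(1-p)\M p_0$ such that $x_1p_0+h_0$ is injective, and let $p_1$ be its range projection. For $1\leq j<L$, put $q_j=1-p-p_1-\dots-p_j$. Choose $h_j\in q_j\M p_j$ such that $q_jx_0p_j+h_j$ is injective, and let $p_{j+1}$ be its range projection. All these choices are possible by \eqref{eq:L} and Lemma \ref{lem:proj}. Define
\[
 a=\varepsilon(1-p)-\sum_{j=1}^{L-1}(h_j+h_j^*),\qquad z_0=x_0-a,\qquad z_1=x_1+h_0+h_0^*.
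\]
Then $a$ is a positive element of $(1-p)\M(1-p)$ with $\norm a\leq2\varepsilon$. Moreover $z_1p_0=x_1p_0+h_0$ and, since $pz_0=0$,
\[
 z_0p_j-(p_1+\dots+p_j)z_0p_j=q_jz_0p_j=q_jx_0p_j+h_j\qquad(1\leq j<L).
\]
By induction, $p_j\in\sum_{i<j}z_0^iz_1p\M$ for $1\leq j\leq L$. Hence there are $c_i\in\M$ with
\[
 P:=p_1+\dots+p_L=\sum_{i=0}^{L-1}z_0^iz_1pc_i,\qquad\norm{1-P}_{2,X}^2\leq3\delta.
\]

\smallskip\noindent\emph{Step 2: lifting to $A$.}
We approximate in $\norm{\cdot}_{2,X}$, without increasing norms. Approximate $a$ by $a'\in\Her(y^\perp)_+$, $h_0$ by $h'\in\overline{y^\perp Ay_0}$, and $c_i$ by $c_i'\in A$. Approximate $p$ by $v=f(y_0)$, where $f$ vanishes near $0$. Put
\[
 u_0=x_0-a',\qquad u_1=x_1+h'+h'^*,\qquad u_i=x_i\quad(i\geq2),\qquad w=\sum_{i=0}^{L-1}u_0^iu_1vc_i'.
\]
If the approximations are close enough, then $\norm{1-ww^*}_{2,X}^2<4\delta$. In $A$ we have the exact relations
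\begin{equation}\label{eq:exact}
 u_0\leq0,\qquad u_0E=0,\qquad Eu_1E=0.
\end{equation}
Put $e=(1-2ww^*)_+$ and $b=1-e\in C^*(ww^*)$. By Chebyshev's inequality, $d_\tau(e)<16\delta$.

We also need two cutoffs. Let $g=\psi(y_0)$, where $0\leq\psi\leq1$ is continuous, $\psi(0)=1$ and $\psi f=0$. Let $k=\min\{y^\perp/t,1\}$ for a small $t>0$. The upper semicontinuous functions $\mu_{y^\perp,\tau}([0,t])$ decrease to $d_\tau(y_0)<\delta$ as $t\to0$. So by compactness we may choose $t$ such that
\[
 gv=0,\qquad kE=0,\qquad d_\tau(1-k)<\delta\quad(\tau\in X).
\]

\smallskip\noindent\emph{Step 3: reaching the remainder $e$.}
Consider the row $Y=(1-k,u_1e,\dots,u_ne)$. Choose $\eta\in(0,1)$ with $\eta':=(1+\norm Y)\sqrt\eta<\varepsilon/6n$, and put
\[
 b'=(\eta-e-bYY^*b)_+=\bigl(b-bYY^*b-(1-\eta)\bigr)_+\in\Her(b).
\]
Since $e+bYY^*b$ has rank less than $(16n+17)\delta$, one has $d_\tau(b')>1-(16n+17)\delta$. By \eqref{eq:delta} and $r$-comparison,
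\[
 e\precsim b'\otimes1_n.
\]
By \cite[Proposition 2.4]{R}, there are $W_1,\dots,W_n\in\overline{b'A}$ with $\sum_iW_i^*W_i=(e-1/2)_+$. The definition of $b'$ gives $W_i^*(e+bYY^*b)W_i\leq\eta$. Thus $\norm{W_i^*e}$ and $\norm{W_i^*bY}$ are at most $\sqrt\eta$, and so $\norm{W_i^*Y}\leq\eta'$. In particular,
\begin{equation}\label{eq:small}
 \norm{W_i^*(1-k)}\leq\eta',\qquad\norm{W_i^*u_ie}\leq\eta'.
\end{equation}
Put $V_i=kW_ig$ and define
\[
 x_0'=u_0+y_0,\qquad x_1'=u_1+y_1+\varepsilon(V_1+V_1^*),\qquad x_i'=u_i+\varepsilon(V_i+V_i^*)\quad(i\geq2).
\]
Then $\norm{x_i'-x_i}\leq5\varepsilon$ for all $i$.

\smallskip\noindent\emph{Step 4: generation.}
Let $B=C^*(1,x_0',\dots,x_n')$. By \eqref{eq:exact}, the positive part of $x_0'$ is $y_0$. So $y_0,u_0\in B$. Since $Eu_1E=0$ and $EV_1=0$, one has $y_1=\lim_jy_0^{1/j}x_1'y_0^{1/j}\in B$. Thus $E\subset B$.

Let $J$ be the closed linear span of $BEA$. It is a closed right ideal of $A$ with $E\subset J$ and $BJ\subset J$. As $V_1v=V_1^*v=0$, we have $u_1v=(x_1'-y_1)v\in J$, and hence $w\in J$. Therefore $b$, $b'$, $W_i$ and $x_i'W_i$ all belong to $J$.

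Suppose $J\neq A$. Then some state vanishes on $J$, and its GNS vector $\xi$ satisfies $J^*\xi=0$. In particular
\[
 E\xi=0,\qquad g\xi=e\xi=\xi,\qquad W_i^*\xi=0,\qquad W_i^*x_i'\xi=0.
\]
It follows that $V_i\xi=W_i\xi-(1-k)W_i\xi$ and $V_i^*\xi=-gW_i^*(1-k)\xi$. Since $\sum_iW_i^*W_i\xi=\xi/2$, we get
\[
 0=\sum_{i=1}^nW_i^*x_i'\xi
 =\frac\varepsilon2\xi+\sum_{i=1}^n\Bigl(W_i^*u_ie-\varepsilon W_i^*(1-k)W_i-\varepsilon W_i^*gW_i^*(1-k)\Bigr)\xi.
\]
By \eqref{eq:small}, the last sum has norm at most $3n\eta'<\varepsilon/2$, a contradiction.

So $J=A$. A dense right ideal of a unital $C^*$-algebra contains the unit, so $1=\sum_jb_je_ja_j$ is a finite sum with $b_j\in B$, $e_j\in E$ and $a_j\in A$. Because $E$ is hereditary, every $x\in A$ satisfies
\[
 x=\sum_{j,l}b_j\,(e_ja_jxa_l^*e_l^*)\,b_l^*\in\operatorname{span}BEB\subset B.\qedhere
\]
\end{proof}

The main theorem follows quickly.

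\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $\rc(A)<n$, the algebra $A$ has $r$-comparison for some $r<n$. If a tuple generates $A$ together with the unit, then by itself it generates an ideal of codimension at most one. This ideal is $A$, because $A$ has no characters. So we may adjoin the unit, and add scalars to the entries of a tuple, freely. The first assertion is now Proposition \ref{prop:final} with $x_i=0$ and $D=A$.

Suppose $A$ is simple. For a dense sequence $(z_j)$ in $A$, a tuple generates if and only if, for all $j$ and $k$, some polynomial in it is within $1/k$ of $z_j$. Thus the generating tuples form a $G_\delta$ set. To prove density, let $(x_0,\dots,x_n)\in A_\sa^{n+1}$ and $\varepsilon>0$. Choose a pure state $\omega$ with $\omega(x_0)=\max\sigma(x_0)$. After adding scalars, $x_0\leq0$ and $\omega(x_0)=\omega(x_1)=0$. Then also $\omega(x_0^2)=0$. By excision of pure states \cite{AAP}, there is $f\in A_+$ of norm one with
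\[
 \norm{x_0f}<\varepsilon,\qquad\norm{fx_1f}<\varepsilon.
\]
After a small change by functional calculus, $f$ acts as a unit on a nonzero hereditary subalgebra $D$. No trace vanishes on $D$, as $A$ is simple. The tuple
\[
 \bigl((1-f)x_0(1-f),\ x_1-fx_1f,\ x_2,\dots,x_n\bigr)
\]
is within $2\varepsilon$ of the given one and satisfies \eqref{eq:flat}. By Proposition \ref{prop:final}, it is a limit of generating tuples.
\end{proof}

\section{Common eigenvectors and optimality}\label{sec:sharp}
As in \cite{ELN1}, we use Villadsen's construction of the second type \cite{V}. The argument in \cite{ELN1} forces a prescribed line to be invariant under the generators. We allow the line to vary over the projective bundle. For two self-adjoint generators this halves the dimension that is needed, and in general it gives the optimal constant.

\begin{lemma}\label{lem:euler}
Let $n\geq1$, and let $m_i\geq2$ and $k_i\geq nm_i$ for $1\leq i\leq l$. Over $Y=\prod_i\C P^{k_i}$, let $\theta$ be the trivial line bundle and $L_i$ the pullback of the tautological line bundle on the $i$th factor. Then any $n+1$ endomorphisms of
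\[
 \mathcal E=\theta\oplus L_1^{\oplus m_1}\oplus\dots\oplus L_l^{\oplus m_l}
\]
have a common eigenvector in some fiber.
\end{lemma}
\begin{proof}
Let $N$ be the rank of $\mathcal E$. Let $S$ be the tautological line bundle over the bundle $P(\mathcal E)$ of lines in $\mathcal E$, and put $H=\operatorname{Hom}(S,\mathcal E/S)$. An endomorphism of $\mathcal E$ induces a section of $H$ that vanishes exactly at its invariant lines. So it suffices to show that the Euler class $c_{N-1}(H)^{n+1}$ of $H^{\oplus(n+1)}$ is nonzero.

Put $t=c_1(S^*)$, $\lambda_i=c_1(L_i)$ and $\psi(t)=\prod_i(t+\lambda_i)^{m_i}$. By the projective bundle theorem, $H^*(P(\mathcal E);\Z)$ is free over $H^*(Y;\Z)$ with basis $1,t,\dots,t^{N-1}$, and $t\psi(t)=0$. Since $H\oplus\theta\cong S^*\otimes\mathcal E$, the class $c_{N-1}(H)$ is the formal derivative of $t\psi(t)$:
\[
 c_{N-1}(H)=\psi(t)+t\psi'(t).
\]
As $m_i\geq2$, the polynomial $\psi$ divides $(\psi')^2$. Hence both $\psi(t)\cdot t\psi'(t)$ and $(t\psi'(t))^2$ vanish, and
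\[
 c_{N-1}(H)^{n+1}=\psi(t)^{n+1}=\psi(0)^n\psi(t).
\]
The polynomial $\psi$ is monic of degree $N-1$, and $\psi(0)^n=\prod_i\lambda_i^{nm_i}\neq0$ because $k_i\geq nm_i$. So this class is nonzero.
\end{proof}

Let $n_1\leq n_2\leq\cdots$ be positive integers and put $m_i=2\cdot3^{i-1}$. For $j\geq0$ define
\[
 Y_j=\prod_{i=1}^j\C P^{n_im_i},\qquad
 \mathcal E_j=\theta\oplus\bigoplus_{i=1}^jL_i^{\oplus m_i},\qquad
 A_j=\Gamma(\operatorname{End}\mathcal E_j).
\]
The bundle $\mathcal E_j$ has rank $3^j$. Take a dense sequence in $\prod_{i=1}^\infty\C P^{n_im_i}$, and let $\zeta_j\in Y_j$ be the image of its $j$th term. Identify $L_{j+1}^{\oplus m_{j+1}}$ with $(\mathcal E_j)_{\zeta_j}\otimes L_{j+1}^{\oplus2}$, and define a unital embedding
\[
 A_j\to A_{j+1},\qquad f\mapsto(f\circ\pi)\oplus\bigl(f(\zeta_j)\otimes1\bigr),
\]
where $\pi:Y_{j+1}\to Y_j$ is the projection. Let $A=\varinjlim A_j$.

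The image of a nonzero $f\in A_j$ is nonzero in every fiber at some later stage, so $A$ is simple. The normalized fiber trace of the image of $f$ in $A_l$ varies by at most $2\cdot3^{j-l}\norm f$ over $Y_l$, so $A$ has a unique trace. Let $p_j\in A_j$ be the projection onto $\theta$. Note that $p_0=1$.

\begin{lemma}\label{lem:lower}
For every $j\geq0$, the algebra $p_jAp_j$ is not generated by its unit and $n_{j+1}+1$ self-adjoint elements.
\end{lemma}
\begin{proof}
Put $n=n_{j+1}$ and let $x_0,\dots,x_n\in p_jAp_j$ be self-adjoint. Choose self-adjoint $x_i^{(l)}\in p_jA_lp_j$ converging to $x_i$. At stage $l>j$, the range of $p_j$ is isomorphic to $\theta\oplus\bigoplus_{j<i\leq l}L_i^{\oplus m_i/3^j}$. Restrict this bundle to a slice $\{\mathrm{pt}\}\times\prod_{j<i\leq l}\C P^{n_im_i}$ and apply Lemma \ref{lem:euler}. The common eigenvector gives a state on $p_jA_lp_j$, which we extend to a state $\omega_l$ on $p_jAp_j$, with $\omega_l((x_i^{(l)})^2)=\omega_l(x_i^{(l)})^2$ for all $i$. A weak$^*$ cluster point $\omega$ satisfies $\omega(x_i^2)=\omega(x_i)^2$. So $\omega$ is a character on $C^*(p_j,x_0,\dots,x_n)$. But $p_jAp_j$ is simple and infinite dimensional, and has no characters.
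\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
For finite $n$, take $n_i=n$ for all $i$. Then $\dim Y_j=2n(3^j-1)$. By \cite[Theorem 5.1]{T2},
\[
 \rc(A_j)\leq\frac{\dim Y_j}{2\operatorname{rank}\mathcal E_j}<n,
\]
and $\rc(A)\leq\liminf_j\rc(A_j)\leq n$ by \cite[Propositions 3.2.3 and 3.2.4]{BRTTW}. Theorem \ref{thm:main} gives $\gen(A)\leq n+2$, while Lemma \ref{lem:lower} with $j=0$ gives $\gen(A)\geq n+2$. By Theorem \ref{thm:main} again, the latter rules out $\rc(A)<n$.

For $n=\infty$, we choose the $n_i$ recursively. Suppose $n_1,\dots,n_j$ are chosen, which determines $A_j$. Since $p_j$ is full in $A_j$, there are $v_1,\dots,v_{N_j}\in A_jp_j$ with $v_1=p_j$ and $\sum_\alpha v_\alpha v_\alpha^*=1$. Choose $n_{j+1}\geq(j+1)N_j^2$, no smaller than the previous terms.

Suppose the limit $A$ were generated by self-adjoint elements $x_1,\dots,x_j$. The map
\[
 \Phi:A\to M_{N_j}(p_jAp_j),\qquad\Phi(x)=(v_\alpha^*xv_\beta)_{\alpha,\beta},
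\]
is a $*$-homomorphism, and the $(1,1)$ entry of $\Phi(x)$ is $p_jxp_j$. So $p_jAp_j$ is generated by the entries of the self-adjoint matrices $\Phi(x_1),\dots,\Phi(x_j)$, and hence by $jN_j^2\leq n_{j+1}$ self-adjoint elements. This contradicts Lemma \ref{lem:lower}. Thus $\gen(A)=\infty$, and $\rc(A)=\infty$ by Theorem \ref{thm:main}.
\end{proof}

\end{document}
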